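# Products of conjugacy classes and topological generation, via root subsystems

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every compact simple Lie group we determine when a product of conjugacy classes has an interior point, and we prove that every convolution of orbital measures is singular or in $L^2$. For the exceptional compact groups we classify the tuples of classes that contain topological generators. For simple algebraic groups, in every characteristic and for arbitrary classes, we show that the sufficient condition of Burness, Gerhardt and Guralnick for topological generation is also necessary. The explicit results rest on Oshima's method for root subsystems.

## 1. Introduction

Let $K$ be a compact connected simple Lie group of rank $r$, with maximal torus $T$, root system $\Phi$, root lattice $Q$ and Weyl group $W$. Let $C_1,\dots,C_t$ ($t\ge2$) be noncentral conjugacy classes, and put $X=C_1\times\dots\times C_t$. Choose $x_i\in C_i\cap T$ and put $\Phi_i=\{\alpha\in\Phi:\alpha(x_i)=1\}$, so that $\dim C_i=|\Phi|-|\Phi_i|$. Let $\mu$ be the convolution of the invariant probability measures on the $C_i$.

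For $0\ne\omega\in\mathbb R\Phi$ put
$$N(\omega)=\{\alpha\in\Phi:(\alpha,\omega)>0\},\qquad d_i(\omega)=\min_{w\in W}|N(\omega)\setminus w\Phi_i|,$$
and consider the inequality
$$\sum_i d_i(\omega)>|N(\omega)|.\tag{$I_\omega$}$$

For classes $C_i$ in a simple algebraic group $G$ and a proper closed subgroup $H$, consider
$$\sum_i\frac{\dim \mathrm{Fix}_{G/H}(x_i)}{\dim G/H}<t-1,\tag{$J_H$}$$
where $x_i\in C_i$ and an empty fixed set contributes $0$. A tuple *generates* if it generates a dense subgroup. It is *irreducible* if it lies in no proper parabolic subgroup.

### Previous results

**Interior points.** Wright [Wr] posed the problem of deciding from root data when $C_1\cdots C_t$ has an interior point. He proved that the inequalities $(I_\omega)$ suffice, solved the problem for $SU(n)$, and left their necessity open. Gupta and Hare [GH2] treated sums of adjoint orbits in the classical Lie algebras, apart from one family in type $D_n$ which they conjectured to be singular. Hare [Ha] treated $SO(2n+1)$.

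**The dichotomy.** The measure $\mu$ was known to be singular or in $L^2$ when all the $C_i$ are equal [GH1, HJSY], and for $SU(n)$ [Wr]. Hare and He [HH] proved this for Lie algebras, and for classes that are exponentials of adjoint orbits of the same dimension. They state the general group case as open.

**Generation.** Burness, Gerhardt and Guralnick [BGG1] proved that the inequalities $(J_H)$ suffice for generation. They deduced that five noncentral classes always suffice in an exceptional group. Complete classifications were known for $SL_n$ [Ge], for elements of prime order in symplectic and orthogonal groups [BGG2], and for unipotent elements of prime order in exceptional groups [Bu].

### New results

A *test vector* is a root or a minuscule coweight. The latter means a vector $\omega\neq 0$ with $(\alpha,\omega)\in\{0,\pm1\}$ for all $\alpha\in\Phi$.

**Theorem 1.** The following are equivalent.

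- (a) $C_1\cdots C_t$ has an interior point.
- (b) $\mu$ is not singular.
- (c) $\mu\in L^2(K)$.
- (d) $(I_\omega)$ holds for all $\omega\ne0$.
- (e) $(I_\omega)$ holds for all test vectors.

**Theorem 2.** Let $K$ be exceptional.

(a) $C_1\cdots C_t$ has an interior point if and only if $\dim X\ge\dim K+r$, with exactly three exceptions. These have $t=2$ and
$$(\Phi;\Phi_1,\Phi_2)=(E_6;D_5,A_4),\quad(E_6;A_5,A_5),\quad(E_7;E_6,D_5)$$
up to order. In them $\dim X=\dim K+r$, but the product is a null set.

(b) $X$ contains a generating tuple if and only if $C_1\cdots C_t$ has an interior point and neither of the following holds:

- $t=2$ and both classes consist of involutions modulo the centre;
- $t=2$, $\Phi=F_4$, and both $\Phi_i$ are of type $C_3$ or $C_3+A_1$.

**Theorem 3.** Let $G$ be a simple algebraic group over an algebraically closed field that is not algebraic over a finite field. For arbitrary noncentral classes, $X$ contains a generating tuple if and only if $(J_H)$ holds for every positive-dimensional maximal closed subgroup $H$.

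**Theorem 4.** Let $G$ be simple and adjoint over $\mathbb C$. For arbitrary noncentral classes the following are equivalent.

- (a) $X$ contains a generating tuple.
- (b) $X$ contains an irreducible tuple with trivial centralizer.
- (c) $(J_H)$ holds for the maximal parabolic subgroups and the centralizers of elements of prime order.

Section 4 also proves the conjecture of Gupta and Hare.

### Method

Oshima [Os] classifies tuples of roots by passing to stabilizers and sorting the remaining roots into *levels*. His key lemma says that the roots of one length in a level form a single orbit. This reduces questions about subsystems to subdiagrams of the extended Dynkin diagram.

We apply this to the stabilizer of a generic tuple in $X$. Averaging over the orbits gives a conditionally negative definite function, and subdiagrams give inequalities between its values (Sections 5–7). Sections 2–4 supply the group-theoretic input, by other tools. We use Bourbaki's numbering and the tables of subsystems in [Os, §10]. A tilde marks a subsystem of short roots.

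## 2. Descent to Levi subgroups

In this section $G$ is a simple algebraic group in any characteristic. Reductive subgroups may be disconnected. A *class product* in $H$ is a product of $t$ classes of $H$ under conjugation by $H^\circ$.

For $Y\subset H^t$ put $\delta_H(Y)=\dim Y-\dim H$, and put $\delta=\delta_G(X)$. For $x\in H$ we have
$$\dim\mathrm{Fix}_{G/H}(x)=\dim G/H-\dim x^G+\dim(x^G\cap H)$$
by [LLS, Prop. 1.14]. Hence, with $\dim\emptyset=-\infty$,
$$(J_H)\iff\delta_H(X\cap H^t)<\delta .$$

Let $\pi:G^t\to G^t/\!/G$ be the quotient by conjugation. We use three known facts, in which $H\le G$ is reductive.

- **(F1)** A class of $G$ meets $H$ in finitely many $H^\circ$-classes [Gu]. So does its closure, which is a finite union of classes.
- **(F2)** The map $H^t/\!/H\to G^t/\!/G$ is finite (Vinberg; Martin [Ma]). So $\pi(H^t)$ is closed, and a fibre of $\pi$ contains only finitely many closed $H^\circ$-orbits of $H^t$.
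- **(F3)** An irreducible tuple has a closed orbit and a finite stabilizer [Ri].

For a cocharacter $\lambda$ of $H$, let $P=P_\lambda$ be the set of $g\in H$ for which $c_\lambda(g)=\lim_{a\to0}\lambda(a)g\lambda(a)^{-1}$ exists. Then $P=L\ltimes U$, where $L=L_\lambda$ is the centralizer of $\lambda$ in $H$ and $U=U_\lambda=\ker c_\lambda$.

The next lemma is due to Lusztig [Lu, §4]. We recall the proof in this notation.

**Lemma 2.1.** If $D$ is an $H^\circ$-class in $H$ and $E$ is an $L^\circ$-class in $L$, then $2\dim(D\cap EU)\le\dim D+\dim E$.

*Proof.* Use induction on $\dim H$; the case $U=1$ is trivial. Let $Z$ be the set of triples $(g,h_1P^\circ,h_2P^\circ)$ with $h_j\in H^\circ$ and $h_j^{-1}gh_j\in EU$. The triples with $g\in D$ give
$$\dim Z\ge\dim D+2\bigl(\dim U+\dim(D\cap EU)-\dim D\bigr).$$
So it suffices to show $\dim Z\le2\dim U+\dim E$.

By the Bruhat decomposition, consider a pair $(P^\circ,nP^\circ)$, where $n$ normalizes a maximal torus containing the image of $\lambda$. Put $\nu=n\lambda$, $E'=nEn^{-1}$ and $u=\dim(U_\lambda\cap U_\nu)$. The $H^\circ$-orbit of the pair has dimension $2\dim U-u$.

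The fibre over the pair is $EU_\lambda\cap E'U_\nu$. The map $(c_\lambda,c_\nu)$ sends it, with fibres of dimension at most $u$, to
$$\{(e,e')\in E\times E':c_\nu(e)=c_\lambda(e')\}.$$
By (F1) the common value lies in one of finitely many classes $F$ of $L_\lambda\cap L_\nu$. By induction, once this value is fixed, each of $e,e'$ varies in dimension at most $(\dim E-\dim F)/2$. So the displayed set has dimension at most $\dim E$. ∎

Let $Y\subset\overline X$ be a class product in $H$ that meets $P^t$. The set $c_\lambda(Y\cap P^t)$ lies in $\overline Y\cap L^t$, a finite union of class products. Since $2\dim P=\dim H+\dim L$, one of them, $Y'$, satisfies
$$2\delta_P(Y\cap P^t)\le\delta_H(Y)+\delta_L(Y').\tag{2.1}$$

**Lemma 2.2.** If $H$ is reductive and $Y\subset\overline X$ is a class product in $H$, then $\delta_H(Y)+\dim Z(H)\le\dim\pi(\overline Y)$.

*Proof.* Use induction on $\dim H$. Suppose $H^\circ\cdot(Y\cap P^t)$ is dense in $Y$ for some $P$ with $U\ne1$. Then $\delta_H(Y)\le\delta_P(Y\cap P^t)$, so (2.1) gives $\delta_H(Y)\le\delta_L(Y')$. Since $Z(H)\subset Z(L)$ and $Y'\subset\overline Y$, induction applies.

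Suppose there is no such $P$. The groups $P_\lambda$ form finitely many $H^\circ$-classes. So the tuples in a dense open subset of $Y$ lie in no $P$ with $U\ne1$. By the Hilbert–Mumford criterion their $H^\circ$-orbits are closed. By (F2), the fibres of $\pi$ on this subset have dimension at most $\dim H-\dim Z(H)$. ∎

**Proposition 2.3.** Let $x\in X$ be irreducible.

1. If a reductive subgroup $H$ contains no conjugate of $x$, then $\delta_H(Y)+\dim Z(H)<\delta$ for every class product $Y\subset\overline X$ in $H$.
2. $(J_P)$ holds for every proper parabolic subgroup $P$.

*Proof.* By (F3), general orbits in $X$ have dimension $\dim G$, so $\dim\pi(\overline X)\le\delta$. The orbit of $x$ is closed and of maximal dimension, so it is a whole fibre of $\pi$. Hence the closed set $\pi(H^t)$ misses $\pi(x)$.

Since $\overline X$ is an irreducible variety, it follows that $\dim\pi(\overline Y)<\dim\pi(\overline X)$. Lemma 2.2 now gives (1). Part (2) follows from (2.1) with $H=G$ and from (1) for the Levi subgroup. ∎

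**Proof of Theorem 3.** By the Borel–Tits theorem, a maximal closed subgroup is parabolic or reductive. So necessity follows from Proposition 2.3 and (F1).

Sufficiency is contained in [BGG1]. Theorem 5 there gives a nonempty open set of tuples lying in no positive-dimensional maximal subgroup. By Theorem 1 and the proof of Corollary 4 there, the tuples generating an infinite group are dense, unless every tuple lies in a Borel subgroup. The open set excludes that alternative. ∎

## 3. The generic subgroup over $\mathbb C$

**Lemma 3.1.** Let $X$ be a product of classes in a connected semisimple group $G$, complex or compact. Multiplication $X\to G$ is a submersion at $x$ if and only if $x$ has finite centralizer. If such an $x$ exists, then $\dim X\ge\dim G+\operatorname{rk}G$.

*Proof.* After translation, the image of the differential is
$$\sum_i\mathrm{Ad}(x_1\cdots x_{i-1})(1-\mathrm{Ad}\,x_i)\mathfrak g.$$
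Its orthogonal complement is the common fixed space of the $x_i$.

For the second claim, move $x$ slightly so that its product is regular semisimple. The fibre through $x$ has local dimension $\dim X-\dim G$. It contains an orbit of a maximal torus, of dimension $\operatorname{rk}G$. ∎

**Proposition 3.2.** Let $G$ be simple and adjoint over $\mathbb C$. Suppose $X$ contains an irreducible tuple but no generating tuple. Then there is an irreducible $y\in X$ such that $\Gamma=\overline{\langle y_1,\dots,y_t\rangle}$ is reductive, contains a maximal torus $T$, and has the following properties.

1. $G\cdot(X\cap\Gamma^t)$ is dense in $X$.
2. $\sum_i\operatorname{rank}(y_i-1\mid M)=\dim M$ for every $\Gamma$-submodule $M$ of $\mathfrak g/\mathrm{Lie}\,\Gamma$.
3. Either $t=2$ and $y_1,y_2$ are involutions inverting $T$, or $\Gamma^\circ$ is semisimple and $Z(\Gamma^\circ)$ is nontrivial and central in $\Gamma$.

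*Proof.* Irreducibility is an open condition, and multiplication is dominant by Lemma 3.1. So every $y$ outside countably many proper closed subsets is irreducible, and its product generates a dense subgroup of a maximal torus. After conjugation, $\Gamma$ is reductive and $y_1\cdots y_t\in T\subset\Gamma$.

Only finitely many reductive subgroups contain $T$. By (F1), we may therefore also assume that $G\cdot Y$ is dense in $X$, where $Y$ is the class product in $\Gamma$ through $y$. This gives (1).

It also gives $\dim X-\dim Y\le\dim V$, where $V=\mathfrak g/\mathrm{Lie}\,\Gamma$. That is, $\sum_i\operatorname{rank}(y_i-1\mid V)\le\dim V$. The reverse inequality holds on every submodule, because $V$ has no $\Gamma$-fixed vector. Complete reducibility gives (2).

Let $M\subset V$ be an irreducible submodule. Its weights have multiplicity one, so it is a sum of $k$ pairwise nonisomorphic irreducible $\Gamma^\circ$-modules. The $y_i$ permute these by permutations $\sigma_i$ with product $1$, which generate a transitive group. Ree's inequality [Ree], a form of the Riemann–Hurwitz formula, says that $\sum_i(k-\mathrm{cyc}\,\sigma_i)\ge2k-2$, where cyc counts cycles. Also
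$$\operatorname{rank}(y_i-1\mid M)\ge(k-\mathrm{cyc}\,\sigma_i)\,\frac{\dim M}{k} .$$
Thus (2) forces $k\le2$.

If $k=2$, exactly two of the $y_i$ swap the two summands. Their squares, and all the other $y_i$, act trivially on $M$. So $M$ is an irreducible representation of a dihedral group, and $T$ acts on it with determinant $1$. Hence $M=\mathfrak g_\beta\oplus\mathfrak g_{-\beta}$ for a root $\beta$.

Let $\Psi\ne\Phi$ be the root system of $\Gamma^\circ$, and let $w\in N_\Gamma(T)/T$.

Suppose $\Psi=\emptyset$. Then $w\beta=\pm\beta$ for every root, so $w=\pm1$. Since $\Gamma\ne T$, every $M$ has $k=2$. An element of $T$ acting trivially on $V$ is trivial, so we obtain the first alternative in (3).

Suppose $\Psi\ne\emptyset$. A root $\beta\notin\Psi$ not orthogonal to $\Psi$ lies in a summand with $k=1$, so $w\beta\equiv\beta\pmod{\mathbb Z\Psi}$. These roots and $\Psi$ span $\mathbb R\Phi$. Hence $\Gamma$ centralizes $Z(\Gamma^\circ)^\circ$, which is then trivial by (F3).

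So $\Psi$ has full rank, and the congruence holds for all roots. Thus $\Gamma$ centralizes $Z(\Gamma^\circ)=\mathrm{Hom}(Q/\mathbb Z\Psi,\mathbb C^*)$. This group is nontrivial because $\mathbb Z\Psi\cap\Phi=\Psi$. ∎

**Proof of Theorem 4.** Clearly (a) implies (b), and (b) implies (c) by Proposition 2.3.

Assume (c). Whenever $(J_H)$ holds, $G\cdot(X\cap H^t)$ is not dense in $X$. So $X$ contains an irreducible tuple. If (a) failed, the group $\Gamma$ of Proposition 3.2 would centralize an element $s\in T$ of prime order. Then property (1) would contradict $(J_{C_G(s)})$. ∎

## 4. Necessity of the inequalities, and the $L^2$ bound

Return to $K$, which we may take simply connected in this section. Add a condition to Theorem 1:

- (f) Some tuple in $X$ has finite centralizer.

By Lemma 3.1 and Sard's theorem, (f) implies (a), and $C_1\cdots C_t$ is null if (f) fails. So (c)⇒(b)⇒(f)⇔(a). Trivially (d)⇒(e).

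**(f) implies (d).** A proper parabolic subgroup of $G=K_{\mathbb C}$ meets $K$ in the centralizer of a nontrivial torus. So a tuple as in (f) is irreducible.

Let $L$ be the Levi subgroup with roots $\Phi\cap\omega^\perp$, and put $k(\omega)=\dim Z(L)$. Choose $W$-conjugates of the $x_i$ attaining the minima $d_i(\omega)$, and let $Y$ be their class product in $L$. Then $\delta-\delta_L(Y)=2\sum_i d_i(\omega)-2|N(\omega)|$. Proposition 2.3 gives
$$2\sum_id_i(\omega)-2|N(\omega)|\ge k(\omega)+1.\tag{4.1}$$

**(f) implies (c).** We estimate characters as in [GH1]. Write $D_\lambda=\chi_\lambda(1)$. By Plancherel's theorem we must show that
$$\sum_\lambda D_\lambda^2\prod_i\bigl|\chi_\lambda(x_i)/D_\lambda\bigr|^2<\infty.$$
Clear the denominator in Weyl's character formula and apply $\prod_{\alpha\in\Phi_i^+}\partial_\alpha$ at $x_i$. With the dimension formula, this gives
$$|\chi_\lambda(x_i)|/D_\lambda\ll\max_{w\in W}\prod_{\alpha\in\Phi^+\setminus w\Phi_i}(\alpha,\lambda+\rho)^{-1}.$$

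Write $\lambda+\rho=\sum m_j\varpi_j$, reordering the fundamental weights so that $m_1\ge\dots\ge m_r\ge m_{r+1}:=1$. Put $s_k=m_k/m_{k+1}\ge1$ and $\eta_k=\varpi_1+\dots+\varpi_k$. Then $k(\eta_k)=k$, and for $\alpha>0$,
$$(\alpha,\lambda+\rho)\asymp\prod_{k:\ \alpha\in N(\eta_k)}s_k .$$
By (4.1), the term indexed by $\lambda$ is
$$\ll\prod_ks_k^{-k-1}=\frac1{m_1\,(m_1\cdots m_r)}\le(m_1\cdots m_r)^{-1-1/r}.$$
This is summable. It remains to prove (e)⇒(f), which we do in Section 6.

**Adjoint orbits.** For $\xi\in\mathfrak k$ and small $\varepsilon>0$, the elements $\xi$ and $\exp\varepsilon\xi$ have the same centralizer. A sum of adjoint orbits has an interior point exactly when some tuple has finite centralizer [Wr, Prop. 2.1]. So our criteria apply to such sums too.

In $D_n$, a pair of type $(A_{n-1},A_{n-2})$, with both subsystems generated by roots $e_i\pm e_j$ in the standard way (type $(SU(n),SU(n-1))$ in [GH2]), has $\dim X=2n^2-2$. This is less than $\dim K+r=2n^2$. By Lemma 3.1 the pair is singular, as conjectured in [GH2].

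## 5. Oshima's lemma and averaging

Let $\Psi$ be generated by a subset $\Theta$ of the simple roots. A *level* is the set of all roots outside $\Psi$ with prescribed coefficients on the simple roots not in $\Theta$.

**Oshima's lemma** ([Os, Lemma 4.3]; see also [DL]). *The roots of a given length in a level form a single $W_\Psi$-orbit.*

Now let $\Psi$ be any subsystem, and let $y_1,\dots,y_t$ lie in the maximal torus. For $v\in Q$ define
$$p(v)=\frac1{|W_\Psi|}\sum_{w\in W_\Psi}\#\{i:(wv)(y_i)\ne1\}.$$
If $\Phi_i$ is the subsystem attached to $y_i$, then $\sum_{\beta\in R}p(\beta)=\sum_i|R\setminus\Phi_i|$ for every $W_\Psi$-stable $R\subset\Phi$. Clearly
$$p(-v)=p(v),\qquad p(u+v)\le p(u)+p(v),\qquad p(2v)\le p(v).$$

For finitely many vectors $u$ in one coset of $Q$, and reals $c_u$ with sum $0$, we have
$$\sum_{u,v}c_uc_v\,p(u-v)\le0.\tag{5.1}$$
Indeed, for fixed $i$ and $w$, the condition $(w(u-v))(y_i)=1$ is an equivalence relation. Its contribution is a negative multiple of $\sum_{\text{classes}}(\sum c_u)^2$.

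Let $p(\mathcal A,\mathcal B)$ be the average of $p(u-v)$ over $\mathcal A\times\mathcal B$. Then (5.1) gives
$$2p(\mathcal A,\mathcal B)\ge p(\mathcal A,\mathcal A)+p(\mathcal B,\mathcal B).\tag{5.2}$$

In both applications below, every irreducible component $\Psi'$ of $\Psi$ will satisfy
$$\sum_{\alpha\in\Psi'}p(\alpha)\ge|\Psi'|+2\operatorname{rk}\Psi'.\tag{C}$$
If $\Psi'$ has one root length, then $p$ has a constant value $p(\Psi')$ on it. In that case (C) says $p(\Psi')\ge1+2/h(\Psi')$, where $h$ is the Coxeter number.

## 6. Test vectors suffice

Assume (f) fails. We find a test vector violating $(I_\omega)$.

Take $x\in X$ of principal orbit type, with stabilizer $S$. Let $T_0\ne1$ be a maximal torus of $S$, and put $L=C_K(T_0)$. The entries of $x$ lie in $L$, so $Z(L)^\circ=T_0$. After conjugation, $T\subset L$ and the root system $\Psi$ of $L$ is generated by a proper subset of the simple roots. The levels are the fibres of restriction from $\Phi\setminus\Psi$ to $T_0$.

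Conjugate the entries of $x$ separately in $L$ to elements $y_i\in T$, and use these to define $\Phi_i$ and $p$. The centralizer of $x$ in $L$ has identity component $T_0$. So Lemma 3.1, applied to each simple quotient of $L$, gives (C).

The group $S$ acts trivially on the normal space of a principal orbit. So each nonzero weight of $T_0$ occurs in $T_xX\otimes\mathbb C$ at most as often as in $\mathfrak k\otimes\mathbb C$. That is,
$$\sum_{\beta\in R}p(\beta)\le|R|\quad\text{for every level }R.\tag{L}$$

If a test vector $\omega$ is orthogonal to $\Psi$, then $N(\omega)$ is a union of levels, and $(I_\omega)$ fails by (L). Such an $\omega$ always exists in types $A_n$ and $G_2$. We show that it also exists in types $B_n,C_n,D_n,F_4$, and then treat type $E$ directly.

### Types $B_n$, $C_n$, $D_n$

Here $\Psi$ is a sum of systems $A_{a-1}$ on blocks of $a$ coordinates, and a system of the ambient type on the last $m$ coordinates. In type $D$ this holds up to a diagram automorphism, and we take $m\ne1$.

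A block $\{e_i\}$ gives a test vector proportional to $e_i$. A block $\{e_i,e_j\}$ gives the root $e_i+e_j$. In types $C$ and $D$ with $m=0$, the vector $\frac12(1,\dots,1)$ works.

In the remaining cases we derive a contradiction. Let $\mathcal A=\{e_1,\dots,e_a\}$ be a block, so $a\ge3$. Let $\mathcal B$ consist of $\pm e_j$ for the last $m$ coordinates, together with $0$ in type $B$. The differences $\mathcal A-\mathcal B$ form a level, so $p(\mathcal A,\mathcal B)\le1$. By (C),
$$p(\mathcal A,\mathcal A)\ge(a^2+a-2)/a^2>1.$$
Hence $p(\mathcal B,\mathcal B)<1$ by (5.2).

*Type $D$.* Every root of $D_m$ occurs twice as a difference in $\mathcal B$. So (C) gives $p(\mathcal B,\mathcal B)\ge1$, a contradiction.

*Type $C$.* Let $\Sigma_s$ and $\Sigma_l$ be the sums of $p$ over the short and long roots of $C_m$. By (C), $\Sigma_s+\Sigma_l\ge2m(m+1)$.

For $m\ge2$ a long root is a sum of two short roots. So $\Sigma_s+\Sigma_l\le2m(m+1)\,p(\text{short})$, and $p(\text{short})\ge1$. Thus $\Sigma_s\ge2m(m-1)$, which also holds for $m=1$. Then $4m^2p(\mathcal B,\mathcal B)=2\Sigma_s+\Sigma_l\ge4m^2$, a contradiction.

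*Type $B$.* The number $\sigma=\sum_{b\in\mathcal B}p(2b)$ is an integer, since $\mathcal B$ is $W_\Psi$-stable. By (C),
$$(2m+1)^2p(\mathcal B,\mathcal B)\ge4m^2+4m+\sigma,$$
so $\sigma=0$. Therefore $p(2u)\le p(2u-2b)\le p(u-b)$ for $u\in\mathcal A$ and $b\in\mathcal B$. Averaging gives $p(2u)\le1$.

The roots $e_i+e_j$ with $i<j\le a$ also form a level. Hence $p(\mathcal A,-\mathcal A)\le1<p(\mathcal A,\mathcal A)$, contradicting (5.2).

### Type $F_4$

By [Os, §10], only two proper subsets $\Theta$ give a $\Psi$ orthogonal to no root.

If $\Theta=\{\alpha_1,\alpha_2,\alpha_4\}$, the level of $\alpha_3$ is $\mathcal A-\mathcal B$, where
$$\mathcal A=\alpha_3+\{0,\alpha_2,\alpha_1+\alpha_2\},\qquad\mathcal B=\{0,-\alpha_4\}.$$
By (C), $p(\mathcal A,\mathcal A)\ge10/9$ and $p(\mathcal B,\mathcal B)\ge1$. So $p(\mathcal A,\mathcal B)>1$, contradicting (L).

If $\Theta=\{\alpha_1,\alpha_3,\alpha_4\}$, take
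$$\mathcal A=\alpha_2+\alpha_3+\{0,\alpha_4,\alpha_3+\alpha_4\},\qquad\mathcal B=\{0,-\alpha_1\}.$$
The same computation and Oshima's lemma give $p>1$ on the short roots in the level of $\alpha_2$. On its long roots $p$ is constant, again by Oshima's lemma. That constant is at least $1$, since $p(\alpha_2)+p(\alpha_1+\alpha_2)\ge p(\alpha_1)\ge2$. This contradicts (L).

### Types $E_6,E_7,E_8$

We compare moments, in the spirit of the index criterion of Andreev, Vinberg and Elashvili. Give the roots squared length $2$ and put $h=h(\Phi)$. Let $h_i$ be the largest Coxeter number of a component of $\Phi_i$, with $h_i=1$ if $\Phi_i=\emptyset$. Call a component attaining it *leading*, and put $\kappa=\sum_i(h-h_i)$.

For a root $\alpha$ we have $|N(\alpha)|=2h-3$. Placing $\alpha$ in a leading component gives $d_i(\alpha)\le2(h-h_i)$. So $(I_\alpha)$ fails if $\kappa\le h-2$.

Choose a unit vector $\xi$ with $\Phi\cap\xi^\perp=\Psi$. An irreducible subsystem $\Xi$ satisfies $\sum_{\beta\in\Xi}(\beta,\xi)^2=2h(\Xi)|\xi_\Xi|^2$, where $\xi_\Xi$ is the projection to $\mathbb R\Xi$. By (L),
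$$2(\kappa-h)\le\sum_{\beta\in\Phi}(p(\beta)-1)(\beta,\xi)^2\le0.\tag{6.1}$$
So $\kappa\le h$. The tuples of leading components still to be considered are listed below. In each case the leading component of $\Phi_i$ is unique.

| $\Phi$ | $\kappa=h-1$ | $\kappa=h$ |
|---|---|---|
| $E_6$ | $(D_5,A_4)$ | $(D_5,D_5,D_5)$, $(D_5,A_3)$, $(D_4,D_4)$, $(D_4,A_5)$, $(A_5,A_5)$ |
| $E_7$ | $(E_6,A_6)$ | $(E_6,E_6,E_6)$, $(E_6,A_5)$, $(E_6,D_4)$, $(D_6,D_5)$, $(D_6,A_7)$ |
| $E_8$ | none | $(E_7,E_6)$, $(E_7,D_7)$ |

Suppose $\kappa=h$. Then (6.1) shows that $\xi$ lies in the span of each leading component and that (L) is always an equality. With $M(\Xi)=\sum_{\beta\in\Xi}(\beta,\xi)^4$, it follows that
$$\sum_iM(\Phi_i)=(t-1)M(\Phi).\tag{6.2}$$
For a unit vector in the span, in standard coordinates,
$$M(A_{n-1})=6+2n\sum\xi_j^4,\qquad M(D_n)=12+4(n-4)\sum\xi_j^4 .$$
For $E_6,E_7,E_8$ the only quartic invariant is $|\xi|^4$, and evaluation in a root direction gives $M=18,24,36$. So the left side of (6.2) is too large in every case except $(A_5,A_5)$ and $(D_6,A_7)$.

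Four pairs remain, and each fails a test.

- In $E_6$, a minuscule $\omega$ has $|N(\omega)|=16$. The $27$-dimensional module contains a half-spin module for $D_5$, and $\Lambda^2$ or its dual for $A_5$ and for $A_4$. So $d_i\le6,8,10$ for $D_5,A_5,A_4$. Hence $(D_5,A_4)$ and $(A_5,A_5)$ fail.
- In $E_7$, a root has $|N(\omega)|=33$. The adjoint module contains $\Lambda^3$ for $A_6$ and $\Lambda^4$ for $A_7$. So $d_i\le12,21,16,17$ for $E_6,A_6,D_6,A_7$. Hence $(E_6,A_6)$ and $(D_6,A_7)$ fail.

This proves Theorem 1. ∎

### Proof of Theorem 2(a)

The bound $\dim X\ge\dim K+r$ is necessary by Lemma 3.1. For $t=2$ it reads
$$|\Phi_1|+|\Phi_2|\le|\Phi|-2r=60,\ 112,\ 224,\ 40,\ 8\tag{6.3}$$
for $E_6,E_7,E_8,F_4,G_2$ respectively.

*Type $E$.* We have shown that (f) fails exactly when $\kappa<h$, or when the leading components are $(A_5,A_5)$ in $E_6$ or $(D_6,A_7)$ in $E_7$. These cases all have $t=2$, with the following leading components.

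- $E_6$: $D_5$ with one of $D_5,A_5,D_4,A_4$; or $(A_5,A_5)$.
- $E_7$: $E_6$ with one of $E_6,D_6,A_7,D_5,A_6$; or $D_6$ with $D_6$ or $A_7$.
- $E_8$: $E_7$ with $E_7$ or $D_8$.

Counting roots shows that only the three stated exceptions satisfy (6.3).

In the other two types we use that $\Phi_i$ is conjugate to a system generated by a proper subdiagram of the extended diagram.

*Type $G_2$.* Here $|N(\omega)|=5$ for every root $\omega$, and $d_i\ge5-|\Phi_i|/2$ with $|\Phi_i|\le6$. So a test can fail only if $t=2$ and $|\Phi_1|+|\Phi_2|\ge10$.

*Type $F_4$.* Here $|N(\omega)|=15$ for every root $\omega$. For $B_4$, a count in standard coordinates gives $d_i=4$ for long $\omega$ and $d_i=5$ for short $\omega$. For $B_3$, $C_3$ and $C_3+A_1$ it gives $d_i\ge8$. Every other $\Phi_i$ has at most $7$ positive roots, so again $d_i\ge8$.

A failing tuple is therefore $(B_4,B_4,B_4)$, with $\dim X=48<56$, or a pair $(B_4,\Phi_2)$. If such a pair satisfies (6.3), then $|\Phi_2|=8$ and some long root $\omega$ is orthogonal to no root of $\Phi_2$. Here $\Phi_2$ is $B_2$, $A_2+\tilde A_1$ or $A_1+\tilde A_2$.

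In these systems every root is orthogonal to another, so $\omega\notin\Phi_2$. Then $\omega^\vee$ takes only the values $\pm1$ on $\Phi_2$. This is impossible, because $\Phi_2$ contains a triple $\beta,\beta',\beta+\beta'$. ∎

## 7. Generation of the exceptional groups

We prove Theorem 2(b). Take $K$ adjoint and $G=K_{\mathbb C}$. Generation is a Zariski-open condition in characteristic $0$ (Guralnick; see [BGG1, §1]). Since $X$ is Zariski dense in its complexification, we may work in $G$.

**Necessity.** Generation implies (f). Two involutions generate a dihedral group.

In $F_4$, the system $C_3=(e_1+e_2)^\perp$ contains $8$ of the $16$ roots outside $B_4$. So in the second listed case there is a class product $Y\subset X$ in $H=\mathrm{Spin}_9$ with $\dim Y\ge\dim X-16$. Thus $\delta_H(Y)\ge\delta$, and Proposition 2.3 excludes generation.

**Sufficiency.** Assume that (f) holds, that no tuple generates, and that the classes are not a pair of involution classes.

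Take $y$ and $\Gamma$ as in Proposition 3.2. Choose $s\in Z(\Gamma^\circ)$ of prime order $\ell$, and put $H=C_G(s)\supset\Gamma$. Then $H^\circ$ is semisimple. So its root system $\Psi$ arises from the extended diagram by deleting a node $\gamma$ with label $\ell$. By Proposition 3.2(2) and complete reducibility,
$$\sum_i\operatorname{rank}(y_i-1\mid M)=\dim M\quad\text{for every $H$-submodule }M\subset\mathfrak g/\mathfrak h.\tag{7.1}$$

### Case 1: $\dim H=|\Phi|/\ell$

This covers $D_8,A_8,2A_4$ in $E_8$; $A_7$ in $E_7$; $3A_2$ in $E_6$; $C_3+A_1$ and $A_2+\tilde A_2$ in $F_4$; and $A_1+\tilde A_1$ in $G_2$.

Reeder [Re] proved that an automorphism of order $m$ of a simple Lie algebra with $n$ roots fixes a subalgebra of dimension at least $n/m$. For prime order this extends at once to reductive Lie algebras. Apply it to $s$ acting on the centralizer $\mathfrak z_i$ of $y_i$ in $\mathfrak g$:
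$$\dim\mathfrak z_i^s\ge|\Phi_i|/\ell.\tag{7.2}$$
Hence $\operatorname{rank}(y_i-1\mid\mathfrak h)\le(\dim C_i)/\ell$. Adding (7.1) gives
$$(1-1/\ell)(\dim X-|\Phi|)\le r.$$
But $\dim X-|\Phi|\ge2r$ by Lemma 3.1. So $\ell=2$, $\dim X=\dim G+r$, and (7.2) is an equality for every $i$.

### Case 2: the other subgroups

Here $H$ is connected, since no nontrivial element of the fundamental group fixes the node $\gamma$. Conjugate the $y_i$ separately in $H$ into the maximal torus, and define $p$ using $W_\Psi$. Equation (7.1) is unchanged. Condition (C) holds by Lemma 3.1 for the simple quotients of $H$.

*$A_2\subset G_2$.* A nontrivial semisimple $g\in SL_3$ has $\operatorname{rank}(g-1)\ge2$ on $\mathbb C^3$. This contradicts (7.1).

*$B_4\subset F_4$.* The weights of $\mathfrak g/\mathfrak h$ are the $16$ short roots on which $s=-1$. The system $\Phi_i$ has at most $6$ short roots unless it is $B_4$, $C_3$ or $C_3+A_1$. In $B_4$ there are $8$. In the other two they form a system $A_3$, and at most $8$ of them have $s=-1$.

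So (7.1) forces $t=2$, with both $\Phi_i$ among these three. Inequality (6.3) excludes $B_4$. This is the second listed exception.

*Type $E$.* Let $R$ be the set of roots whose $\gamma$-coefficient is $1$ modulo $\ell$. It spans an eigenspace of $s$. It consists of two levels, with coefficients $1$ and $1-\ell$. By Oshima's lemma, each lies in one $W_\Psi$-orbit.

The sum of the first level is a positive multiple of the fundamental weight of $\gamma$. So some root in it pairs negatively with the lowest root $\alpha_0$, and $s_{\alpha_0}$ carries that root to the second level. Thus $R$ is a single $W_\Psi$-orbit, and (7.1) gives $p(\gamma)=1$.

Take a path through $\gamma$ in the extended diagram, with $a-1$ nodes in one component $\Psi'$ and $b-1$ nodes in the other component $\Psi''$. It generates a system $\{e_i-e_j\}$ of type $A_{a+b-1}$. Applying (5.2) to the first $a$ and the last $b$ of the $e_i$ gives
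$$2=2p(\gamma)\ge(1-1/a)\,p(\Psi')+(1-1/b)\,p(\Psi'').$$
By (C), the right side has the following lower bounds.

| $\Phi$ | $\Psi'+\Psi''$ | $(a,b)$ | lower bound |
|---|---|---|---|
| $E_6$ | $A_1+A_5$ | $(2,4)$ | $2$ |
| $E_7$ | $A_1+D_6$ | $(2,6)$ | $2$ |
| $E_7$ | $A_2+A_5$ | $(3,5)$ | $98/45$ |
| $E_8$ | $A_2+E_6$ | $(3,6)$ | $25/12$ |

The last two rows are impossible. In the first two, (C) is an equality for both components.

There remains $A_1+E_7\subset E_8$. Here $R=\mathcal A-\mathcal B$, where $\mathcal A=\{\pm\alpha_0/2\}$ and $\mathcal B$ is the set of $56$ minuscule weights of $E_7$. Each weight has $27$, $27$ and $1$ others at squared distance $2$, $4$ and $6$. The Weyl group is transitive on the pairs at each distance. Let $p_2,p_4,p_6$ be the corresponding values of $p$.

Apply (5.1) with $c_u=(u,e)$ and sum over an orthonormal basis of vectors $e$. This gives $9p_2\le9p_4+p_6$. The triangle inequality gives $p_6\le p_2+p_4$. Hence
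$$27p_4+p_6=\tfrac{14}5(9p_4+p_6)+\tfrac95(p_4-p_6)\ge\tfrac{117}5p_2 .$$
So $p(\mathcal B,\mathcal B)\ge\frac9{10}p_2\ge1$ by (C). Also $p(\mathcal A,\mathcal A)\ge1$ and $p(\mathcal A,\mathcal B)=1$. By (5.2), condition (C) is again an equality for both components.

In each surviving case of type $E$ we therefore have $\dim X=\sum_{\beta\in\Phi}p(\beta)=|\Phi|+2r$.

### The case of equality

It remains to exclude $\dim X=\dim G+r$. The smallest classes in $E_6,E_7,E_8,G_2$ have dimensions $32,54,112,6$. Classes in $F_4$ have dimension $16$ or at least $28$. Hence $t=2$, and (6.3) is an equality.

By the tables of subsystems, the solutions are:

- the three exceptions of Theorem 2(a), which violate (f);
- $(A_7,A_7)$ in $E_7$, $(D_8,D_8)$ in $E_8$, $(C_3+A_1,C_3+A_1)$ in $F_4$, and $(A_1+\tilde A_1,A_1+\tilde A_1)$ in $G_2$, all of which are pairs of involutions;
- $(B_4,\Phi_2)$ in $F_4$ with $|\Phi_2|=8$, and $(A_2,\Phi_2)$ in $G_2$ with $|\Phi_2|=2$.

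The last two can only come from Case 1 with $\ell=2$. There $H$ is connected, so we may place $y_2$ in the maximal torus. Equality in (7.2) then reads
$$r+|\Phi_2\cap\Psi|=|\Phi_2|/2.$$
This is impossible in $G_2$. In $F_4$ it forces $s=-1$ on all of $\Phi_2$, which is impossible on a triple $\beta,\beta',\beta+\beta'$. This proves Theorem 2(b). ∎
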